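# Universality of the critical exponents of FK random maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Fortuin–Kasteleyn (FK) random planar maps of parameter $q\in(0,4)$ whose weights are modified by an arbitrary weak local interaction. The interaction may have either sign and may involve both the map and the FK configuration. We show that, at a suitably chosen temperature, the string susceptibility exponent, the two-point connectivity exponent and the nesting exponents of the loops take the values predicted by Liouville quantum gravity. The proof removes the interaction by a convergent change of variables on Temperley–Lieb diagrams, which remains valid up to the critical point.

**Keywords.** Fortuin–Kasteleyn percolation, random planar maps, universality, string susceptibility, nesting of loops, Schwinger–Dyson equations.

**Mathematics Subject Classification.** 60K35, 60D05, 05A16, 82B27.

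## 1 Introduction

**FK random maps.** Let $\mathcal M_N$ be the set of pairs $(\mathbf M,\mathbf G)$, where $\mathbf M$ is a rooted planar map with $N$ edges and $\mathbf G$ is a spanning subgraph. Write $e(\mathbf G)$ for the number of edges of $\mathbf G$, and $\ell$ for the number of loops between $\mathbf G$ and its dual $\mathbf G^\dagger\subset\mathbf M^\dagger$. The critical FK map is sampled with weight $q^{\ell/2}$. Sheffield [She] encoded it by a random word, and Chen [Che] used this encoding to prove its local convergence. We fix $q\in(0,4)$ and set
$$n=\sqrt q=2\cos\pi\theta,\qquad \theta\in(0,\tfrac12),\qquad s=\frac1{1-\theta}\in(1,2).$$
The model is a discretization of Liouville quantum gravity with $\gamma^2=4/s$. Much of its interest comes from the prediction [KPZ] that its exponents depend on $q$ alone, and not on the microscopic weights.

**Local interactions.** Add the edges of $\mathbf G$ and $\mathbf G^\dagger$ to the Tutte quadrangulation of $\mathbf M$, and let $\mathbf A$ be the dual of the resulting triangulation. It is a cubic map with $2N$ vertices and $N+2$ faces. A face is *black* if it is a vertex of $\mathbf M$, and *white* otherwise. Each vertex meets two bichromatic half-edges, which make up the loops, and one monochromatic edge, called a *rung*. Black rungs are the edges of $\mathbf G$. This identifies $\mathcal M_N$ with the set of such coloured cubic maps with a marked loop edge [BBG, §2.1].

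A *pattern* $H\subset\mathbf A$ is a connected subgraph, not necessarily induced. It retains the three half-edges at each of its $|H|$ vertices, their cyclic order, and the colours of the corners. An *interaction of strength* $\varepsilon>0$ is a real function $J$ on isomorphism classes of patterns with $|J(H)|\le\varepsilon^{|H|}$. We give $(\mathbf M,\mathbf G)$ the weight
$$n^{\ell}\;t^{\,2e(\mathbf G)-N}\exp\Big(\sum_{H\subset\mathbf A}J(H)\Big),\tag{1}$$
and denote by $Z_N$ the total weight of $\mathcal M_N$. The parameter $t$ controls the temperature, and the critical FK map is the case $J=0$, $t=1$. By inclusion–exclusion, (1) covers every energy obtained by summing a small function of a fixed-radius neighbourhood over the vertices of $\mathbf A$.

**Critical exponents.** We write $\asymp$ for equality up to factors bounded above and below as $L\to\infty$.

**Theorem 1.** *Let $q\in(0,4)$ and $n<n_1<2$. There are $\varepsilon_0,C>0$ such that, for every interaction of strength $\varepsilon\le\varepsilon_0$, there is $t_c$ with $|t_c-1|\le C\sqrt\varepsilon$ and the following properties. Take $t=t_c$, and let $g_c$ be the radius of convergence of $\sum Z_Ng^N$.*

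1. *We have $\sum_{N\ge L}Z_N\,g_c^N\asymp L^{-s}$.*
2. *Sample $(\mathbf M,\mathbf G)$ and a vertex $v$ of $\mathbf M$ or $\mathbf M^\dagger$ with probability proportional to $g_c^N$ times (1). Let $D$ be the number of loops separating $v$ from the root vertex. For each $n'=2\cos\pi\theta'\in[0,n_1]$, with $\theta'\in(0,\frac12]$,*
$$\mathbb E\big[(n'/n)^{D}\,\big|\,N\ge L\big]\asymp L^{s(\theta-\theta')}.$$
3. *If $J$ is invariant under exchanging the colours, one can take $t_c=1$.*

The first statement says that the string susceptibility exponent is $1-4/\gamma^2$. Taking $n'=0$ in the second, $v$ belongs to the cluster of the root with conditional probability $\asymp L^{-s(1/2-\theta)}$. This exponent equals $\frac14,\frac13,\frac25$ for $q=1,2,3$. Taking $n'$ near $n$ and applying Chernoff's bound gives $D/\log L\to s\cot(\pi\theta)/\pi$ in probability. The theorem concerns tails up to constants. We do not prove asymptotics for each $Z_N$, uniqueness of $t_c$, or a scaling limit.

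The published work on these exponents follows two routes. The first uses Sheffield's bijection [BLR, GS]. The second uses matrix models and nested loops [Kos, EK, GJSZ, BBG]; in particular, the nesting exponents of the solvable model were found in [BBD]. The two routes are combined in [BDS]. For $J=0$, convergence to the Liouville quantum gravity sphere is established in the recent preprint [OAI1]. These works use the exact form of the weights, and a general $J$ destroys both the independence of Sheffield's letters and the independence of the two sides of a loop. On the square lattice, stability under weak interactions is known for the Ising model [GGM, OAI2]. Some smallness assumption is to be expected, since a strong bending energy can break the colour symmetry spontaneously [BBG].

We write Tutte's equation for (1) as a Schwinger–Dyson equation on Temperley–Lieb diagrams, in the spirit of [GJSZ]. We then remove every strand from the perturbation by a change of variables. This is inspired by free transport [GSh, Nel], which treats perturbations of Gaussian laws, and by the use of equations of motion to simplify observables in quiver gauge theories [CKV]. The main new estimate is Lemma 6. It needs only exponential bounds on boundary partition functions, so it holds at criticality. What remains is a two-cut problem of the type solved in [EK, GJSZ, BBG]. We solve it again because we need signed potentials and uniform control near the critical point.

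Section 2 derives the Schwinger–Dyson equation, Section 3 constructs the change of variables, and Section 4 studies the two-cut problem. Theorem 1 is proved in Section 5. The appendix contains two lemmas on positive series.

## 2 More on the interacting model

Throughout, $|t-1|\le\frac14$ and $\varepsilon$ is small. A vertex lies in at most $C^j$ patterns of size $j$. Modifying $k$ vertices therefore changes the energy by $O(k)$.

### 2.1 Maps with a boundary

A *word* $w$ is a cyclic sequence of half-edges, called *letters*, around a vertex with coloured corners. A letter is $\mathsf X$ if both of its sides are black and $\mathsf Y$ if both are white. It is $\mathsf c$ if it leads from black to white, and $\mathsf c^*$ otherwise. There is one empty word of each colour. A *link pattern* $\pi$ is a non-crossing perfect matching of the letters $\mathsf c,\mathsf c^*$.

Consider connected planar maps with one *boundary vertex* of type $w$, whose letters are labelled, and any number of cubic vertices as above. We give weight $g$ to each face, $n$ to each closed loop, and $t$ or $t^{-1}$ to each black or white rung. Each pattern avoiding the boundary vertex has weight $e^{J(H)}$. Let $\tau_g(w,\pi)$ be the total weight of the maps whose loop edges induce $\pi$. Thus $\tau_g(\emptyset)=g$. For any rotation-invariant family $\tau$, set
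$$\|\tau\|_K=\sup_wK^{-|w|}\sum_\pi|\tau(w,\pi)|.$$

Let $Z(g)=\tau_g(\mathsf X)$. Erasing the boundary vertex, its rung and its neighbour leaves a map with a marked loop edge. Hence the coefficient of $g^{N+2}$ in $Z(g)$, and also in $\tau_g(\mathsf Y)$, is within a constant factor of $Z_N$.

**Lemma 2.** *(a) For small $g$ we have $\|\tau_g\|_{1/16}\le2g$.*

*(b) Given $g_0>0$, there is $K$ such that, for $g_0\le g<\min(g_c,1)$ and $j\ge0$,*
$$\|\tau_g\|_K\le K/2,\qquad\|\partial_g^j\tau_g\|_K\le K\,Z^{(j)}(g).$$

*Proof.* A map with boundary $w$ and $k$ cubic vertices has $F=1+(|w|+k)/2$ faces and at most $3(F-1)$ edges. These maps have total weight at most $C^{F-1}g^F$, which gives (a).

For (b), we close a non-empty boundary. Insert an extra letter $\mathsf X$ or $\mathsf Y$ in a corner of $w$, and join it to a univalent vertex, which becomes the new boundary. Then replace the old boundary vertex by cubic vertices in three steps:

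- Attach a cubic vertex to each $\mathsf X$, turning it into two loop half-edges.
- Each black corner now lies between two loop half-edges. Join them at a new vertex, which leaves a $\mathsf Y$.
- Attach all the letters $\mathsf Y$ to one new loop.

Given $w$ and the corner, this operation is injective. It adds between $0$ and $C|w|$ faces and changes the rest of the weight by a factor at most $C^{|w|}$. Since $\binom Fj$ increases with $F$,
$$\sum_\pi\partial_g^j\tau_g(w,\pi)\le C^{|w|}Z^{(j)}(g),$$
with $C$ depending on $g_0$. Merging the boundary vertices of two maps gives $Z^2/g\le\tau_g(\mathsf{XX})\le CZ$, so $Z$ is bounded. Now take $K$ large. ∎

For large $K$ these bounds are summable over $w$. Thus $\tau_g$ is a norm-convergent power series in $g$, continuous in $t$.

### 2.2 The Schwinger–Dyson equation

A *diagram* is a word with a link pattern drawn inside its vertex, up to rotation. Its arcs are called *strands*. A *potential* is a linear combination of diagrams. A *vector field* is a linear combination of diagrams with a distinguished half-edge, the *slot*, which is not counted as a letter.

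Let $P$ be a vector field, and let $S$ be a potential or a vector field. We define $P\triangleright S$ by joining the slot of $P$ to a letter of $S$ with matching colours, contracting the new edge, and summing over the letters. Thus $P$ acts as a derivation. We write $\delta\mathsf X=A$ for the field that replaces $\mathsf X$ by $A$.

Let $\Gamma$ be a connected planar map whose vertices are diagrams, with some letters unpaired. Each face carries a word $w$. To *fill* the face with $\tau$ is to insert each link pattern $\pi$ with weight $\tau(w,\pi)$, erasing each closed loop for a factor $n$. Filling all faces gives a number $\langle\Gamma\rangle_\tau$. Filling all but one gives a potential.

Let $P^{\circlearrowleft}$ be the sum of the maps obtained by joining the slot of $P$ to one of its own letters. Each has two faces. Let $\operatorname{div}_\tau P$ be the potential obtained by filling one of them, summed over both choices. We say that $\tau$ *solves* the potential $V$ if
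$$E(Q):=\langle Q\triangleright V\rangle_\tau-\langle Q^{\circlearrowleft}\rangle_\tau=0\quad\text{for every vector field }Q.\tag2$$

Write $[a|b]$ for the one-strand diagram with $a$ on its black side and $b$ on its white side, and set
$$V_0=\frac{\mathsf X^2}{2t}+\frac{t\mathsf Y^2}2+[1|1]-[\mathsf X|1]-[1|\mathsf Y].$$
We introduce a letter $\mathsf z$, equal to $\mathsf X-\frac12$ in black regions and to $\frac12-\mathsf Y$ in white ones. The last three terms of $V_0$ then equal $[1|\mathsf z]-[\mathsf z|1]$. For a potential or vector field expanded in $\mathsf z,\mathsf c,\mathsf c^*$, let $\|\cdot\|_r$ be the $\ell^1$ norm with weight $r$ per letter.

**Lemma 3.** *Fix $r\ge1$ and $K$ as in Lemma 2. For small $\varepsilon$ there is a potential $W(\tau,t)$, holomorphic on $\|\tau\|_K<K$, such that $\|W\|_r\le C\sqrt\varepsilon$ and $\tau_g$ solves $V_0+W(\tau_g,t)$.*

*Proof.* For a pattern $H$, let $\omega(H)$ be the sum of $\prod_{H'\in\mathcal S}(e^{J(H')}-1)$ over the sets $\mathcal S$ of patterns with union $H$. Such a set has total size at least $|H|$, so
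$$|\omega(H)|\le\varepsilon^{|H|/2}\prod_{H'\subset H}\big(1+2\varepsilon^{|H'|/2}\big)\le(e\sqrt\varepsilon)^{|H|}.$$
Consider a planar pattern $H$ with a marked unpaired half-edge, and fill with $\tau$ every face except the one containing that half-edge. Multiply by $\omega(H)$ and by the weights of the rungs of $H$, and divide by the number of letters in the unfilled face. Define $-W$ as the sum over all such marked patterns. Those of size $k$ number at most $C^k$ and contribute at most $(C_{K,r}\sqrt\varepsilon)^k$ to the norm.

The contribution of the quadratic part of $V_0$ to (2) counts maps with boundary $Q$, the slot being treated as a letter whose edge has weight one. If this edge returns to $Q$, we obtain $\langle Q^{\circlearrowleft}\rangle$. Otherwise it leads to a cubic vertex $v$. Expand the interaction as a sum over sets of patterns, and let $H$ be the component of their union that contains $v$.

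If there is no such component, contracting the edge gives the cubic terms of $V_0$. Otherwise, the sum over patterns disjoint from $H$ restores the interaction independently in each face, and gives $-\langle Q\triangleright W\rangle$. The division by the number of letters compensates for the choice of a letter in $\triangleright$. This proves (2) coefficientwise in $g$, and all sums converge absolutely. ∎

## 3 Removing the interaction

A potential is *normal* if it has no strand. It then consists of a black and a white power series in $\mathsf z$.

**Proposition 4.** *Fix $K\ge1$, and let $\rho$ be large. If $\|\tau\|_K<K$ and $\|W\|_{\rho+2}$ is small enough, there are a family $\tilde\tau$ and a normal potential $U$ such that*
$$\|\tilde\tau-\tau\|_{K+1}+\|U\|_{\rho+1}\le C\|W\|_{\rho+2},\qquad\|\tilde\tau\|_{1/8}\le2\|\tau\|_{1/16},\qquad\tilde\tau(\emptyset)=\tau(\emptyset).$$
*They are holomorphic in $(\tau,W,t)$ and real for real data. If $\tau$ solves $V_0+W$, then $\tilde\tau$ solves $V_0+U$. For $t=1$ the construction commutes with exchanging the colours.*

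### 3.1 Flows

Filling a face with $i$ letters from $\{\mathsf z,\mathsf c,\mathsf c^*\}$ in $P^{\circlearrowleft}$ costs at most
$$2\|\tau\|_{K+1}(2K+3)^i.\tag3$$
Indeed $n\le2$, and each closed loop, with at most one exception, uses two of these letters. We take $\rho\ge20K$. Then (2) extends by continuity to all $Q$ with $\|Q\|_{\rho/2}<\infty$.

Define $P^*\tau(w,\cdot)$ by joining the slot of $P$ to a letter of $w$, filling with $\tau$, recording the link pattern induced on $w$, and summing over the letters. For $r\ge\rho$, $0<\delta<1$ and $\kappa\le K+1$, we have
$$\|P\triangleright S\|_{r-\delta}\le\frac{\|P\|_r\|S\|_r}\delta,\qquad\|P^*\tau\|_{\kappa+\delta}\le\frac{\|P\|_\rho\|\tau\|_\kappa}\delta,\qquad\|\operatorname{div}_\tau P\|_r\le C\|\tau\|_{K+1}\|P\|_r.\tag4$$
The first two bounds follow from $kx^{k-1}\le(x+\delta)^k/\delta$, and the third from (3).

Applying (4) $k$ times with loss $\delta/k$ bounds the $k$-th powers of $P\triangleright$ and $P^*$ by $(k\|P\|_r/\delta)^k$. So if $\|P\|_r\le\delta/12$, the exponentials $e^{\sigma P\triangleright}$ and $e^{\sigma P^*}$ converge for $|\sigma|\le2$ with total loss $\delta$. They differ from the identity by $O(\|P\|_r/\delta)$. Put
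$$\tau_\sigma=e^{\sigma P^*}\tau,\qquad V^\sigma=e^{-\sigma P\triangleright}V+\int_0^\sigma e^{-(\sigma-\sigma')P\triangleright}\operatorname{div}_{\tau_{\sigma'}}P\,d\sigma'.$$

**Lemma 5.** *If $\tau$ solves $V$, then $\tau_1$ solves $V^1$.*

*Proof.* Let $E_\sigma$ be the functional (2) for $(\tau_\sigma,V^\sigma)$. Differentiating $\langle\Gamma\rangle_{\tau_\sigma}$ attaches $P$ to an unpaired letter of $\Gamma$, and $\partial_\sigma V^\sigma=-P\triangleright V^\sigma+\operatorname{div}_{\tau_\sigma}P$. Hence
$$\partial_\sigma E_\sigma(Q)=\langle P\triangleright(Q\triangleright V^\sigma)-Q\triangleright(P\triangleright V^\sigma)\rangle+\langle Q\triangleright P^{\circlearrowleft}\rangle-\langle P\triangleright Q^{\circlearrowleft}\rangle.$$
Set $[P,Q]=P\triangleright Q-Q\triangleright P$. In the first bracket, the terms where both fields attach to $V^\sigma$ cancel, leaving $\langle[P,Q]\triangleright V^\sigma\rangle$.

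Next, $\langle(P\triangleright Q)^{\circlearrowleft}\rangle-\langle P\triangleright Q^{\circlearrowleft}\rangle$ counts the maps in which each slot is joined to a letter of the other field. It is therefore symmetric in $P$ and $Q$. Thus $\partial_\sigma E_\sigma(Q)=E_\sigma([P,Q])$. Iterated brackets have finite norm by (4). All derivatives of the holomorphic function $\sigma\mapsto E_\sigma(Q)$ therefore vanish at $0$. ∎

### 3.2 Removing one strand

Given a normal potential $U$, let $u_1,u_2$ be the derivatives of its black and white parts, and set
$$v_1(z)=t^{-1}(z+\tfrac12)+u_1(z),\qquad v_2(z)=t(z-\tfrac12)+u_2(z).$$
Write $\mathcal LP=P\triangleright(V_0+U)-\operatorname{div}_\tau P$.

**Lemma 6.** *Let $\rho$ be large and $r\ge\rho$. Suppose that $\|\tau\|_{K+1}\le2K$ and $\|u_i\|_r\le1$. Every potential $W$ can be written as $W=\mathcal LP+U^\circ$, with $U^\circ$ normal and*
$$\|U^\circ\|_r\le2\|W\|_r,\qquad\|P\|_{r-\delta}\le C\delta^{-1}\|W\|_r.$$
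*The pair $(P,U^\circ)$ is linear in $W$ and holomorphic in $(\tau,U,t)$.*

*Proof.* Let $S$ be a diagram with $k$ letters and at least one strand. Its regions form a tree. Choose a leaf, say a white one; black leaves are treated by exchanging the colours. Then $S=A\,\mathsf c\,\mathsf z^j\mathsf c^*$, with the two displayed ends paired. Let $P_S$ be the sum of the fields
$$\delta\mathsf c=\sum_{a+b=j-1}\mathsf z^aA\,\mathsf c\,\mathsf z^b,\qquad\delta\mathsf X=-\mathsf z^jA.$$
Applied to $V_0+U$, the first gives $S-\mathsf z^jA\,\mathsf{cc}^*$ by telescoping. The second gives $\mathsf z^jA\,\mathsf{cc}^*-\mathsf z^jA\,v_1(\mathsf z)$. Hence
$$S=\mathcal LP_S+\mathcal RS,\qquad\mathcal RS=\mathsf z^jA\,v_1(\mathsf z)+\operatorname{div}_\tau P_S.$$

The first term of $\mathcal RS$ has norm at most $3r^{k-1}$. In the divergence of $\delta\mathsf c$, one face contains all of $\mathsf z^a$ and the other all of $\mathsf z^b$. So at most $2(i+1)$ terms have a filled face of length $i$, *whatever the value of $j$*. For $\delta\mathsf X$ there are at most two such terms. By (3),
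$$\|\operatorname{div}_\tau P_S\|_r\le CK\sum_{i\ge0}(i+2)(2K+3)^ir^{k-3-i}\le CKr^{k-3}.$$
Thus $\|\mathcal RS\|_r\le\frac12\|S\|_r$ for large $\rho$. Also $\|P_S\|_{r-\delta}\le k(r-\delta)^{k-2}\le\delta^{-1}\|S\|_r$.

Average these definitions over the leaves of $S$, and set $P_S=0$ and $\mathcal RS=0$ for normal $S$. Let $W'=(1-\mathcal R)^{-1}W$. The lemma holds with $P=P_{W'}$ and $U^\circ$ the normal part of $W'$. ∎

### 3.3 Proof of Proposition 4

We use Newton's iteration, as in KAM theory. Let $\delta_j=2^{-j-6}$, $r_0=\rho+2$ and $r_{j+1}=r_j-4\delta_j$. At step $j$ we have a family $\tau$ and a potential $V_0+U_j+W_j$, starting from $U_0=0$ and $W_0=W$. Put $e_j=\|W_j\|_{r_j}$.

Write $W_j=\mathcal LP+U^\circ$ by Lemma 6, and run the flow of $P$ for unit time. The new potential is $V_0+U_{j+1}+W_{j+1}$, where $U_{j+1}=U_j+U^\circ$ and
$$\begin{aligned}W_{j+1}={}&(e^{-P\triangleright}-1+P\triangleright)(V_0+U_j)+(e^{-P\triangleright}-1)W_j\\&+\int_0^1\big(e^{-(1-\sigma)P\triangleright}\operatorname{div}_{\tau_\sigma}P-\operatorname{div}_\tau P\big)\,d\sigma.\end{aligned}$$
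By (4), $e_{j+1}\le C\delta_j^{-4}e_j^2$. For small $e_0$ this gives $e_j\le32^{-j}e_0$.

Step $j$ changes the $u_i$ by $O(e_j/\delta_j)$. It changes $\tau$ by a relative amount $O(e_j/\delta_j^2)$, at the cost of adding $\delta_j$ to the index of its norm. These changes sum to $O(e_0)$, and $\sum\delta_j=1/32$. So the hypotheses of Lemma 6 persist, and the iteration converges uniformly with the stated bounds. Lemma 5 shows that (2) holds at every step, and hence in the limit. Each step is holomorphic, preserves reality and $\tau(\emptyset)$, and treats the colours symmetrically. ∎

### 3.4 Some consequences

Apply Proposition 4 to $\tau_g$ and the potential of Lemma 3. Both $u=(u_1,u_2)$ and $\Psi:=\tau(\mathsf X)-\tilde\tau(\mathsf X)$ are holomorphic functions of $\tau$ on $\|\tau\|_K<K$, of size $O(\sqrt\varepsilon)$. Here $u$ is measured in the norm $\|\cdot\|_\rho$. By Cauchy's estimates and Lemma 2, their derivatives in $g$ satisfy
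$$\|u'\|+|\Psi'|\le C\sqrt\varepsilon\,Z',\qquad\|u''\|+|\Psi''|\le C\sqrt\varepsilon\,(Z''+Z'^2).\tag5$$

For $\rho/2<|z|<\rho$, let $R=(z-\mathsf z)^{-1}$. Let $f_1(z)$ and $f_2(z)$ be the black and white values of $\tilde\tau(R)$. Use (2) with $\delta\mathsf z=R$ in each colour, and with $\delta\mathsf c=R\,\mathsf c\,R$. Since $\mathsf zR=zR-1$, we obtain
$$\langle v_1R\rangle-\langle[R|1]\rangle=f_1^2,\qquad\langle v_2R\rangle+\langle[1|R]\rangle=f_2^2,\qquad\langle[1|R]-[R|1]\rangle=nf_1f_2.\tag6$$
The function $\langle v_iR\rangle-v_i(z)f_i(z)$ is holomorphic in $|z|<\rho$. Therefore
$$f_1^2+f_2^2-nf_1f_2-v_1f_1-v_2f_2\quad\text{extends holomorphically to }|z|<\rho.\tag7$$

## 4 The two-cut problem

In this section the data $\mathbf d=(g,t,u)$ are free real parameters. A *two-cut solution* consists of real intervals $I_1<I_2$ and bounded holomorphic functions $f_i$ on $\widehat{\mathbb C}\setminus I_i$ such that $f_i=g/z+O(z^{-2})$ and
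$$f_1^++f_1^--nf_2=v_1\ \text{ on }I_1,\qquad f_2^++f_2^--nf_1=v_2\ \text{ on }I_2.\tag8$$
Here $\pm$ denotes the two boundary values. Such a pair satisfies (7), since the expression there has no jump. Set
$$m=\tfrac g2+[z^{-2}]f_1,\qquad g_*=\frac1{8(2+n)},\qquad\mathbf d_*=(g_*,1,0).$$

**Proposition 7.** *Fix $g_0\in(0,g_*)$, and let $\rho$ be large. There are analytic functions $b,T$ near $\mathbf d_*$, and an analytic family of two-cut solutions on an open set $\mathcal O$, with the following properties.*

*(a) The set $\mathcal O$ contains $(g,1,0)$ for $g_0\le g<g_*$, and it coincides with $\{|T|<b\}$ near $\mathbf d_*$. The gradient of $m$ is bounded on $\mathcal O$.*

*(b) At $\mathbf d_*$ we have $b=0$, $\partial_gb<0$ and $\partial_tT\ne0$. Moreover $T=0$ whenever $v_2(z)=-v_1(-z)$.*

*(c) Near $\mathbf d_*$,*
$$m=m_0(\mathbf d)+b^s\,\mathcal N(b^{s-1},T/b,\mathbf d),\tag9$$
*where $m_0$ and $\mathcal N$ are bounded and holomorphic, the latter for $|T/b|<2$, and $\mathcal N(0,0,\mathbf d_*)>0$.*

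### 4.1 Construction

Take parameters $\mathbf p=(z_0,B,\varphi,\Lambda)$ with $B,\Lambda>0$ and $0<\varphi<\pi$. Write $x_k=x+k\Lambda$; all sums over $k$ run over $\mathbb Z$. The function
$$z(x)=z_0+B\sum_k\frac{\sin\varphi}{\cosh x_k-\cos\varphi}$$
is even and elliptic of order two, with periods $\Lambda,2\pi i$ and residues $\mp iB$ at $\pm i\varphi$. It maps $i\pi+[0,\Lambda/2]$ and $[0,\Lambda/2]$ onto intervals $I_1<I_2$. Functions on $\widehat{\mathbb C}\setminus I_1$ correspond to even $\Lambda$-periodic functions on $|\operatorname{Im}x|<\pi$. The same holds for $I_2$ after translating by $i\pi$.

Put $\alpha=e^{-\theta\Lambda}$ and $\beta=e^{-(1-\theta)\Lambda}$, and define $\mathcal K(x)=\sum_ke^{\theta x_k}/(e^{x_k}-1)$. Then $\mathcal K(x+2\pi i)=e^{2\pi i\theta}\mathcal K(x)$, and for $|\operatorname{Re}x|<\Lambda$,
$$\mathcal K(x)=\frac{e^{\theta x}}{e^x-1}+\sum_{j\ge0}\Big(\frac{\beta(\alpha\beta)^je^{(\theta-1-j)x}}{1-\beta(\alpha\beta)^j}-\frac{\alpha(\alpha\beta)^je^{(\theta+j)x}}{1-\alpha(\alpha\beta)^j}\Big).\tag{10}$$

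Let $p_1,p_2$ solve $2p_1-np_2=v_1$ and $2p_2-np_1=v_2$, and put $P_i=p_i\circ z$. Take small fixed circles around $\pm i\varphi$, and take $\rho$ so large that $|z|<\rho/2$ on them. Outside these circles and their translates, set
$$\mathcal G(x)=\sum_\pm\frac1{2\pi i}\oint_{\pm i\varphi}\mathcal K(x-x')\chi_\pm(x')\,dx',\qquad\chi_\pm=\mp\frac{e^{\pm i\pi\theta}P_1-P_2}{2i\sin\pi\theta},\tag{11}$$
$$F_1(x)=P_1(x)+\mathcal G(x)+\mathcal G(-x),\qquad F_2(x)=P_2(x)+e^{-i\pi\theta}\mathcal G(x)+e^{i\pi\theta}\mathcal G(-x).$$

The difference $\mathcal G-\chi_\pm$ extends holomorphically inside the circle around $\pm i\varphi$. It follows that $F_1,F_2$ extend across $i\varphi$. They are $\Lambda$-periodic, with $F_1(-x)=F_1(x)$ and $F_2(2\pi i-x)=F_2(x)$. Hence $F_i=f_i\circ z$ for bounded holomorphic functions $f_i$ on $\widehat{\mathbb C}\setminus I_i$. The relation $\mathcal G(x+2\pi i)=e^{2\pi i\theta}\mathcal G(x)$ gives (8). We therefore have a two-cut solution as soon as
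$$F_i(i\varphi)=0,\qquad-iB\,F_i'(i\varphi)=g\qquad(i=1,2).\tag{12}$$
These are four real equations for $\mathbf p$.

Define $\mathsf T=\sum_\pm\frac1{2\pi i}\oint e^{-\theta x}\chi_\pm\,dx$. When $u=0$, the $p_i$ are affine and the integrals are residues. For a constant $a$ we then have
$$\mathcal G(x)=\sum_k\frac{e^{\theta x_k}(a-\mathsf Te^{-x_k})}{2(\cosh x_k-\cos\varphi)}.\tag{13}$$

The construction has a symmetry. Replacing $(v_1,v_2)$ by $(-v_2(-z),-v_1(-z))$, and $(z_0,\varphi)$ by $(-z_0,\pi-\varphi)$, replaces $\mathcal G(x)$ by $-e^{-i\pi\theta}\mathcal G(x+i\pi)$. This preserves (12) and changes the sign of $\mathsf T$.

### 4.2 The unperturbed solution

Take $t=1$, $u=0$, $z_0=0$ and $\varphi=\pi/2$. Then $\mathsf T=0$, $a=-B/((2-n)\cos\frac{\pi\theta}2)$ and $f_2(z)=-f_1(-z)$. Define
$$\mathfrak e_\nu(x)=\sum_k\frac{\sinh\nu x_k}{\sinh x_k},\qquad\mathfrak h(x)=\sum_k\frac{\cosh\theta x_k-1}{\sinh x_k}.$$
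Formula (13) gives
$$F_1(\tfrac{i\pi}2+x)=\frac1{2(2+n)}-\frac B{2-n}\Big(\tan\tfrac{\pi\theta}2\;\mathfrak e_\theta(x)-i\,\mathfrak h(x)\Big).$$
Since $1/z(\frac{i\pi}2+x)=ix/B+O(x^3)$, the equations (12) hold for every $\Lambda$ with
$$B=\frac{\tan\frac{\pi\theta}2}{2\,\mathfrak e_\theta(0)},\qquad g=\frac{\mathfrak h'(0)}{4(2+n)\,\mathfrak e_\theta(0)^2},\qquad m-\frac g2=\frac{B^3\tan\frac{\pi\theta}2\;\mathfrak e_\theta''(0)}{2(2-n)}.\tag{14}$$

**The endpoints are non-degenerate.** The jump $F_1(x+i\pi)-F_1(x-i\pi)$ is a non-zero multiple of the odd part of $\sum_ke^{\theta x_k}/\cosh x_k$. With $\vartheta(x)=\sum_ke^{-x_k^2/\Lambda}$, this sum is a positive multiple of
$$\vartheta(x-\theta\Lambda/2)/\vartheta(x-\Lambda/2).$$
Indeed both functions are $\Lambda$-periodic, have multiplier $-e^{i\pi\theta}$ under $x\mapsto x+i\pi$, and have a single simple pole, at $i\pi/2$.

The difference $\vartheta(x-\theta\Lambda/2)-\vartheta(x+\theta\Lambda/2)$ is a multiple of the Dirichlet heat kernel of $(0,\Lambda/2)$. It is positive inside this interval and has non-zero derivative at both ends. So the jump of $f_i$ has constant sign, and $F_i'\ne0$ at the half-periods corresponding to the endpoints of $I_i$.

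**The Jacobian of (12) is invertible.** Let $\partial$ be a variation of $\mathbf p$ in its kernel, and set $\Omega_i=z'\,\partial F_i-F_i'\,\partial z$. This is $z'$ times the variation of $f_i$ at fixed $z$, and that variation is $O(z^{-2})$. So $\Omega_i$ is holomorphic and $\Lambda$-periodic on its closed strip. By (8),
$$\Omega_1(x+i\pi)+\Omega_1(x-i\pi)=n\,\Omega_2(x+i\pi),\qquad\Omega_2(x)+\Omega_2(x+2\pi i)=n\,\Omega_1(x).\tag{15}$$
On the Fourier mode $e^{i\omega x}$, a non-zero solution requires $4\cosh^2\pi\omega=n^2$, which is impossible. Thus $\Omega_i=0$. At the half-periods we have $z'=0$ and $F_i'\neq0$, so all four endpoints are stationary. The parameters $\mathbf p$ are smooth functions of the endpoints, given by elliptic integrals. Hence $\partial\mathbf p=0$.

In particular $dg/d\Lambda\ne0$ in (14). As $\Lambda\to0$, Riemann sums give $\Lambda\mathfrak e_\theta(0)\to\pi\tan\frac{\pi\theta}2$ and $\mathfrak h'(0)=O(1/\Lambda)$. So $g\to0$, and the cuts shrink to $\mp\frac12$. As $\Lambda\to\infty$ we have $g\to g_*$. Therefore (14) parametrizes $0<g<g_*$, and each $f_i$ is the Cauchy transform of a positive measure of mass $g$. The implicit function theorem extends this solution to a neighbourhood of any compact part of the segment.

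**Expansion at $g_*$.** As $\Lambda\to\infty$ we have $\alpha\beta=\beta^s\gg\beta^2$. Up to $o(\beta^s)$,
$$\mathfrak e_\theta(0)=\theta+2\beta,\qquad\mathfrak e_\theta''(0)=-\tfrac13\theta(1-\theta^2)+2(1-\theta)^2\beta,\qquad\mathfrak h'(0)=\tfrac12\theta^2-2(1-\theta)\beta+4\beta^s.$$
Hence, for some $c_*>0$,
$$\frac g{g_*}=1-\frac{4\beta-8\beta^s}{\theta^2}+o(\beta^s),\qquad m-\frac g2=-c_*\Big(1-\frac{12\beta}{\theta(1+\theta)}\Big)+o(\beta^s).\tag{16}$$

### 4.3 Proof of Proposition 7

By (10), the equations (12) and the moment $m$ are holomorphic in $(z_0,B,\varphi,\alpha,\beta,\mathbf d)$ near the critical solution, with $\alpha$ and $\beta$ treated as *independent* small variables.

Take $\alpha=0$ and $u=0$. Write $y_0=\cos\varphi$, $B'=B\sin\varphi$ and $\hat\beta=\beta/(1-\beta)$, so that $y:=\cosh x=y_0+B'/(z-z_0)$. Set
$$\psi_\nu(y)=\cos(\nu\arccos y),\qquad A_\pm(y)=a\,\psi_\theta(\pm y)\mp\mathsf T\,\psi_{1-\theta}(\pm y).$$
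By (10) and (13), with the upper sign for $i=1$,
$$f_i-p_i=\frac{A_\pm(y)}{y-y_0}\pm2a\hat\beta\,\psi_{1-\theta}(\pm y).$$
The condition $f_i=g/z+O(z^{-2})$ becomes
$$A_\pm(y_0)=-B'p_i',\qquad A_\pm'(y_0)\pm2a\hat\beta\,\psi_{1-\theta}(\pm y_0)=-p_i(z_0),$$
$$B'\big(\tfrac12A_\pm''(y_0)+2a\hat\beta\,\psi_{1-\theta}'(\pm y_0)\big)=g.$$

Linearize at the critical solution, where $z_0=y_0=\mathsf T=\beta=0$. The system splits by symmetry into two blocks. The differences of the first and of the third pair of equations give
$$\sin\tfrac{\pi\theta}2\,(a\theta\dot y_0-\dot{\mathsf T})=\frac{B'\dot t}{2+n},\qquad(1+\theta)\,a\theta\dot y_0+(1-\theta)\dot{\mathsf T}=0,$$
and the sum of the second pair determines $\dot z_0$. This block is invertible, and $\dot{\mathsf T}$ is a non-zero multiple of $\dot t$. In the other block, the first two equations determine $a$ and $B'$, and the third reads
$$g=\frac{\theta^2/2-2(1-\theta)\hat\beta}{4(2+n)(\theta+2\hat\beta)^2}.$$
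Its derivative in $\beta$ is negative.

We may thus solve (12) for $(z_0,B,\varphi,\beta)$ as holomorphic functions of $(\alpha,\mathbf d)$. Let $b(\mathbf d)$ and $T(\mathbf d)$ be the values of $\beta$ and $\mathsf T$ at $\alpha=0$. The computation above and the symmetry of §4.1 prove (b).

When $\beta=\mathsf T=0$, formula (10) shows that $\mathcal G$ does not depend on $\alpha$. So the solution is independent of $\alpha$ on $\{b=T=0\}$. Use $(b,T,u)$ as coordinates. Then each of $z_0,B,\varphi,\beta,m$ differs from its value at $\alpha=0$ by $\alpha(bH_1+TH_2)$, for some holomorphic $H_1,H_2$.

It remains to impose $\alpha=\beta^{s-1}$. This equation reads
$$\alpha=b^{s-1}\big(1+\alpha(H_1+H_2\,T/b)\big)^{s-1}.$$
For $|T|<2b$ it has a unique small solution. This solution is $b^{s-1}$ times a holomorphic function of $(b^{s-1},T/b,\mathbf d)$, equal to $1$ when its first argument vanishes. We obtain (9), and expressions of the same form for $z_0,B,\varphi,\beta$. All have bounded gradients.

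By (16), along the unperturbed segment $m$ is an affine function of $g$, plus a positive multiple of $\beta^s$, plus $o(\beta^s)$. So $\mathcal N(0,0,\mathbf d_*)>0$. Finally, let $\mathcal O$ be the union of the cone near $\mathbf d_*$ and a thin neighbourhood of the rest of the segment. The two families agree on the overlap by local uniqueness. ∎

## 5 Proof of Theorem 1

We choose the constants in this order: $g_0$ small, then $K$, then $\rho$, then a small $\eta>0$, then $g_1<g_*$ close to $g_*$, and finally $\varepsilon$. We take $|t-1|\le t_0:=C_0\sqrt\varepsilon$, where $C_0$ is large and independent of $\varepsilon$. Section 3 provides a path $\mathbf d(g)=(g,t,u(g))$ for $g_0\le g<\min(g_c(t),1)$. By (1), $g_c(t)$ is continuous in $t$.

**Identification of the solution.** Let $g_0\le g\le2g_0$. Both the pair $(f_1,f_2)$ of §3.4 and the two-cut solution for $\mathbf d(g)$ satisfy (7). In both pairs, $f_1$ and $f_2$ are series in negative powers of $z+\frac12$ and $z-\frac12$. Their $\ell^1$ norms on the circles $|z\pm\frac12|=\frac14$ are at most $32g$. For the first pair this follows from $\|\tilde\tau\|_{1/8}\le4g$, and for the second from §4.2 and continuity.

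Taking the principal part of (7) on the first circle gives
$$(z+\tfrac12)f_1=g+t\,[f_1^2-nf_1f_2-u_1f_1]_-,$$
and there is a similar equation for $f_2$. In these norms the system has Lipschitz constant $O(g+\sqrt\varepsilon)<1$, so the two pairs coincide. By analytic continuation in $g$,
$$Z(g)=m(\mathbf d(g))+\Psi(g)\tag{17}$$
as long as $g<g_c$ and the path stays in $\mathcal O$.

On this range, (5) and (17) give $Z'\le C+C\sqrt\varepsilon Z'$. Hence
$$Z'\le C,\qquad\|u'\|\le C\sqrt\varepsilon.\tag{18}$$
Moreover, the path cannot stay in $\mathcal O$ and converge to a point of $\mathcal O$ as $g\uparrow g_c$. Otherwise (17) would express $Z$ as a holomorphic function of $(g,\tau_g)$ whose derivative in $\tau$ is $O(\sqrt\varepsilon)$. This is excluded by Lemma 2 and Lemma 8 in the appendix.

**Choice of the temperature.** It follows that $g_c>g_1$. For small $\varepsilon$, the point $\mathbf d(g_1)$ lies in the narrow cone $\{|T|<\eta b\}$. By (18) and Proposition 7(b), while the path is in the wider cone $\{|T|<b\}$,
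$$b'\le-c,\qquad|T'|\le C\sqrt\varepsilon<\eta c/2.\tag{19}$$

Let $g^+\le g_c$ be the supremum of the values up to which the path stays in the narrow cone. If $b(g^+)>0$, then $g^+<g_c$ by the preceding paragraph. The path then leaves through one of the sides $T=\pm\eta b$, and it does so transversally by (19). The corresponding sets of values of $t$ are disjoint and open in $[1-t_0,1+t_0]$.

We have $T(g,1,0)=0$, $\partial_tT\ne0$ and $\|u\|\le C\sqrt\varepsilon$. So for large $C_0$, the function $T$ is bounded away from zero along the paths with $t=1\pm t_0$, with opposite signs. Both sets are therefore non-empty. By connectedness some $t_c$ belongs to neither, and for it $b(g^+)=0$.

If $J$ is colour-symmetric and $t=1$, Proposition 4 gives $v_2(z)=-v_1(-z)$. Then $T=0$ along the path, and we may take $t_c=1$. This proves the third statement.

**String susceptibility.** Let $t=t_c$. By (18) and (19), $b\asymp g^+-g$. Differentiating (9) twice along the path, with $|T/b|\le\eta$ and $T'=O(\eta)$, gives
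$$m''=b^{s-2}\Big(s(s-1)\,\mathcal N(0,0,\mathbf d_*)\,b'^2+O\big(\eta+\|\mathbf d-\mathbf d_*\|+b^{s-1}\big)\Big)+O(1+\|u''\|).$$
The bracket lies between two positive constants. By (5), the terms $\|u''\|$ and $\Psi''$ are $O(\sqrt\varepsilon(Z''+1))$, so they can be absorbed in (17). Hence
$$Z''(g)\asymp(g^+-g)^{s-2}\qquad(g\uparrow g^+).$$
This diverges, so $g^+=g_c$. Lemma 9 now gives the first statement. Since $s>1$, the law in the second statement is well defined.

**Nesting.** Fix $n'\in[0,n_1]$. We allow link patterns, diagrams and vector fields to carry a *puncture* in one of the regions cut out by their arcs. Gluing two punctured objects gives zero. When an operation produces a link pattern or a diagram, an erased loop has weight $n'$ if it surrounds the puncture in the resulting disc, and weight $n$ otherwise.

The test fields $Q$ in (2) carry in addition a *root region*. In $\langle\cdot\rangle$, loops separating the root from the puncture have weight $n'$. The two rules are consistent, because $Q$ lies outside every disc in which loops have been erased.

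Let $\tau_g^\bullet$ count maps with a marked face, where the closed loops separating this face from the boundary have weight $n'$. The puncture records the region containing the face. Put $Z^\bullet=\tau_g^\bullet(\mathsf X)+\tau_g^\bullet(\mathsf Y)$. Up to a bounded factor, the coefficient of $g^{N+2}$ in $\tau^\bullet_g(\mathsf X)$ is the sum of $(n'/n)^D$ times (1) over triples of size $N$.

Sections 2 and 3 apply to $\tau+\tau^\bullet$ with three changes:

- In Lemma 2(b), insert the extra letter in a corner of the punctured region. No new loop then separates the marked face from the new boundary, so $\|\partial_g^j\tau_g^\bullet\|_K\le K\partial_g^jZ^\bullet$.
- In Lemma 3, the marked face may lie in a filled face of $H$, so $W$ acquires a punctured part.
- In Lemma 6, use only unpunctured leaves. There is at least one, since a tree with an edge has two leaves.

The remaining estimates use only that loop weights are at most $2$, so the constants can be chosen independently of $n'$. The unpunctured outputs are unchanged. The punctured ones are linear in $\tau^\bullet$, so by scaling no prior bound on $\tau^\bullet$ is needed. Thus $u^\bullet$ and $\tilde\tau^\bullet-\tau^\bullet$ are images of $\tau^\bullet$ under linear maps of norm $O(\sqrt\varepsilon)$, holomorphic in $\tau$.

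Let $f_i^\bullet=\tilde\tau^\bullet(R)$ and $g_0\le g\le2g_0$. Take the punctured parts of the first and third identities in (6), with the root on the black side. The right side of the third becomes $nf_1^\bullet f_2+n'f_1f_2^\bullet$, and its term $\langle[1|R]\rangle$ is holomorphic on $|z+\frac12|\le\frac14$. Hence
$$(2f_1-nf_2-v_1)f_1^\bullet-(n'f_2^\bullet+u_1^\bullet)f_1\tag{20}$$
is holomorphic on this disc. The same holds with the colours exchanged. By the contraction used above, these conditions and $f_i^\bullet\sim g/z$ determine the $f_i^\bullet$.

We construct the solution explicitly. Define $p_i^\bullet$ from $u^\bullet$ as in §4.1, with $n'$ in place of $n$. Define $\mathcal G^\bullet$ by (11), with $\theta'$ in place of $\theta$ and $z'(p_i^\bullet(z)-g/z)$ in place of $P_i$. Set
$$\Omega_1=z'p_1^\bullet(z)+\mathcal G^\bullet(x)-\mathcal G^\bullet(-x),\qquad\Omega_2=z'p_2^\bullet(z)+e^{-i\pi\theta'}\mathcal G^\bullet(x)-e^{i\pi\theta'}\mathcal G^\bullet(-x).$$
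As in §4.1, the functions $\Omega_i/z'$ are holomorphic off $I_i$ and equal $g/z+O(z^{-2})$. They satisfy (8) with $(n',u^\bullet)$ in place of $(n,v)$, and have at most inverse square-root singularities. So (20) has no jump and its singularities are removable. Hence $f_i^\bullet=\Omega_i/z'$.

By analytic continuation, $\tilde\tau^\bullet(\mathsf X)$ and $\tilde\tau^\bullet(\mathsf Y)$ equal the corresponding moments $m_1^\bullet,m_2^\bullet$ of this solution wherever $Z^\bullet$ converges in $[g_0,g_c)$. These moments are linear in $(g,u^\bullet)$ and holomorphic in $\mathbf p$. Near the critical point, (10) makes them holomorphic in
$$(z_0,\;B,\;\varphi,\;e^{-\theta'\Lambda},\;e^{-(1-\theta')\Lambda}).$$
All bounds are uniform in $n'\le n_1$. Thus $Z^\bullet\le C+C\sqrt\varepsilon Z^\bullet$, so $Z^\bullet$ is bounded. By Lemma 8, it converges for all $g<g_c$.

When $z_0=0$, $\varphi=\pi/2$ and $u^\bullet=0$, the Fourier argument used for (15) identifies the solution as
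$$\Omega_1(x)=-\frac g{\cos\frac{\pi\theta'}2}\sum_k\frac{\sinh(1-\theta')x_k}{\cosh x_k},\qquad\Omega_2(x)=\Omega_1(x-i\pi).$$
Expanding at $i\pi/2$ gives
$$m_i^\bullet=\frac g2-gB\tan\tfrac{\pi\theta'}2\;\mathfrak e_{1-\theta'}(0),\qquad\mathfrak e_{1-\theta'}(0)=1-\theta'+(2+o(1))\,e^{-\theta'\Lambda}.$$
So the coefficient of $e^{-\theta'\Lambda}$ in $m_i^\bullet$ is negative and bounded away from zero, uniformly in $n'\le n_1$. This persists for small $\varepsilon$. For $\theta'=\frac12$ the two exponential variables coincide, and we add their coefficients.

Along the path, $e^{-\theta'\Lambda}=\beta^{s\theta'}$ with $s\theta'<1$. The parameters $z_0,B,\varphi$ have bounded derivatives, while $\beta\asymp g_c-g$ and $-d\beta/dg\asymp1$. Hence the derivative of each of $\tau_g^\bullet(\mathsf X)$ and $\tau_g^\bullet(\mathsf Y)$ is a positive term $\asymp(g_c-g)^{s\theta'-1}$, plus an error $O(1+\sqrt\varepsilon\,\partial_gZ^\bullet)$. Adding the two relations bounds $\partial_gZ^\bullet$, and substituting back gives
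$$\partial_g\tau_g^\bullet(\mathsf X)\asymp(g_c-g)^{s\theta'-1}.$$
By Lemma 9, $\mathbb E[(n'/n)^D;\,N\ge L]\asymp L^{-s\theta'}$. Dividing by the case $n'=n$ proves the second statement. ∎

## A Two lemmas on positive series

**Lemma 8.** *Let $f$ have non-negative coefficients and finite radius of convergence $R$. Let $y$ be a Banach-valued power series with $\|y^{(j)}(g)\|\le Kf^{(j)}(g)$ for $j\ge1$ and $g<R$ close to $R$. Let $F$ be holomorphic and uniformly bounded on balls of a fixed radius around the points $(g,y(g))$, with $K\|\partial_yF\|\le\frac12$ at these points. Then $f(g)=F(g,y(g))$ cannot hold for all $g<R$ close to $R$.*

*Proof.* Suppose that it does, and let $\phi_k(h)=\sum_{j=1}^kf^{(j)}(g)h^j/j!$ for $h\ge0$. Comparing Taylor coefficients and using Cauchy's estimates for $F$ gives
$$\phi_k\le Ch+\tfrac12\phi_k+C(h+\phi_k)^2$$
whenever $h+\phi_k$ is below a fixed constant. By continuity, $\phi_k(h)\le C'h$ on an interval $[0,h_0]$ independent of $k$ and $g$. Positivity then shows that $f$ converges at $g+h_0$. This is false for $g$ close to $R$. ∎

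**Lemma 9.** *Let $a_N\ge0$, let $j$ be an integer, and let $0<\sigma<j$. If the $j$-th derivative of $\sum a_Nx^N$ is $\asymp(1-x)^{\sigma-j}$ as $x\uparrow1$, then $\sum_{N\ge L}a_N\asymp L^{-\sigma}$.*

*Proof.* We have $\sum N^ja_Ne^{-N/L}\asymp L^{j-\sigma}$, and so $\sum_{L\le N<2L}a_N\le CL^{-\sigma}$. Summing dyadically gives the upper bound. For small fixed $\delta$, the same estimate shows that the terms with $N\notin[\delta L,L/\delta]$ contribute at most half of the first sum. The remaining terms give the lower bound. ∎
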